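\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,mathtools,enumerate}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\mc}[1]{\mathcal{#1}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The Stokes conjecture with vorticity]{The Stokes conjecture for rotational water waves, with and without critical layers}
\author{Claude}
\date{Autonomous unpublished manuscript}

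\begin{abstract}
We prove the Stokes conjecture for steady gravity waves on finite depth with an arbitrary Lipschitz vorticity distribution: if the flow is unidirectional and the surface is not flat, then every stagnation point on the surface is a corner of $120^\circ$. The same holds for periodic waves with constant vorticity, with or without critical layers. The proof rests on a local classification of surface stagnation points that needs no sign condition on the vorticity or the stream function, and which shows that such points are isolated. Finally, we show that the conjecture is false for general flows with critical layers, by constructing periodic waves with an analytic surface and a stagnation point at every crest.
\end{abstract}

\maketitle

\section{Introduction}

Bernoulli's law limits the height of a steady gravity wave. The surface can rise no further than to the level where the fluid is at rest relative to the wave. A wave that reaches this level is called extreme, and the points where it does so are stagnation points. Stokes \cite{Stokes} argued that the surface must have a corner of $120^\circ$ at such a point. For irrotational waves this was confirmed in \cite{AFT,Plotnikov} under assumptions of symmetry and monotonicity, which were later removed in \cite{VW11}.

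The velocity gradient is unbounded at a corner, so a bounded vorticity should not affect the angle. It has therefore long been expected that the conjecture of Stokes also holds for rotational waves, such as the limits of the large-amplitude waves found in \cite{CS}; see \cite{Varvaruca} for the history. There is, however, an obstruction with no irrotational counterpart: a parallel flow with vorticity can have a surface that consists entirely of stagnation points. An extreme wave might resemble such a flow near its crest.

V\u{a}rv\u{a}ruc\u{a} \cite{Varvaruca} showed that a symmetric, locally monotone crest with stagnation has either a corner of $120^\circ$ or a horizontal tangent. V\u{a}rv\u{a}ruc\u{a} and Weiss \cite{VW12} removed the structural assumptions, at the price of allowing for cusps, whose nonexistence is the subject of \cite{McCurdy,DPY}. Write the equation for the stream function as $\Delta\psi+\gamma(\psi)=0$, with $\psi>0$ in the fluid and $\psi=0$ on the surface. For Lipschitz $\gamma$, the results of \cite{Varvaruca,VW12} exclude horizontal tangents when $\gamma(0)\ge0$; see \cite{DY} for recent work on these degenerate points by means of monotonicity formulas. The remaining case $\gamma(0)<0$ includes the favorable vorticities for which limiting waves are constructed in \cite{Varvaruca,KL23}. Whether a nontrivial wave can then have a horizontal tangent at a stagnation point is recorded as an open problem in \cite{KL23,KL21}.

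All of these results assume that $\psi$ has one sign. This leaves out many waves with critical layers, which are now known to exist in abundance. They were constructed for constant vorticity in \cite{Wahlen,CSV}, for affine vorticity in \cite{EEW,AV}, and for general vorticity distributions in \cite{Varholm,WW}. Our starting point is the paper \cite{AV} by Aasen and Varholm. It shows that waves with affine vorticity are analytic as long as there is no stagnation on the surface, and observes that the linearized problem is not Fredholm at a parallel flow whose surface is at rest. We ask what happens when the surface does stagnate.

Our main result, Theorem~\ref{thm:stokes}, settles the problem above. For every Lipschitz vorticity distribution, each stagnation point on the surface of a nontrivial unidirectional wave over a flat bed is a corner of $120^\circ$. No symmetry, monotonicity, periodicity or decay is assumed. The conclusion also holds for periodic waves without interior stagnation points, and for all periodic waves with $\sup\gamma'<\pi^2/d^2$, where $d$ is the height of the stagnation level above the bed. The latter class includes every periodic wave with constant vorticity, whether or not it overhangs or has critical layers.

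No local argument can prove this, because there are local counterexamples. Instead, we determine all possible local behaviors in Theorem~\ref{thm:local}, with no assumption on the sign of $\psi$. A stagnation point on a nontrivial wave is either a Stokes corner or a \emph{rounded crest}, where the surface is asymptotic to $y=-Cx^{2k-2}$ for an integer $k\ge2$. In particular, it is isolated. Near a rounded crest, the difference between $\psi$ and a parallel flow changes sign in a definite pattern, and it is this pattern that the flat bed rules out. The main difficulty in the local result is that the slow current near the crest could carry trains of ever shorter waves, possibly with corners of their own. We exclude these by a monotonicity property of the flow force.

Some restriction on the flow is needed in Theorem~\ref{thm:stokes}. In Theorem~\ref{thm:example} we construct smooth periodic waves over a flat bed, with critical layers, whose surface is analytic and stagnant at every crest. The construction uses a deep layer of affine vorticity in which many modes are resonant, an idea inspired by the large kernels in \cite{AV,KL18}.

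The paper is organized as follows. Section~\ref{sec:eq} formulates the problem and collects basic estimates. In Section~\ref{sec:blowup} we find the leading behavior of the stream function at a stagnation point, and in Section~\ref{sec:local} that of the surface. The Stokes conjecture is proved in Section~\ref{sec:stokes}, and the waves with rounded crests are constructed in Section~\ref{sec:example}.

\section{The governing equations}\label{sec:eq}

We consider two-dimensional incompressible flow without surface tension, in a frame moving with the wave, and scale the density and the gravitational acceleration to one. The fluid occupies a domain $\Omega$ between a flat bed $B=\{y=-d\}$ and a free surface $S$. The relative velocity $\mathbf u$ and the pressure $P$ satisfy
\begin{equation}\label{eq:euler}
(\mathbf u\cdot\nabla)\mathbf u=-\nabla(P+y),\qquad \dv\mathbf u=0\qquad\text{in }\Omega,
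\end{equation}
with $\mathbf u$ tangent to $B$ and $S$, and $P=0$ on $S$. We identify $(x,y)$ with $z=x+iy$.

\subsection{Stream function formulation}
If $\mathbf u=(\psi_y,-\psi_x)$, then \eqref{eq:euler} says that the vorticity $-\Delta\psi$ is constant along streamlines. This is the case if it is locally a function of $\psi$. We place the level $y=0$ so that the Bernoulli constant vanishes, and arrive at
\begin{subequations}\label{eq:problem}
\begin{align}
\Delta\psi+\gamma(\psi)&=0&&\text{in }\Omega,\label{eq:pde}\\
\psi&=m&&\text{on }B,\\
\psi=0,\quad|\nabla\psi|^2+2y&=0&&\text{on }S.\label{eq:surface}
\end{align}
\end{subequations}
Thus $S$ lies in $\{y\le0\}$, and its stagnation points are those with $y=0$. The vorticity distribution $\gamma\colon\R\to\R$ is Lipschitz with constant $L>0$, and we set $\Gamma(p)=\int_0^p\gamma$. Since $\psi$ will be bounded, locally Lipschitz distributions are also covered.

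\begin{definition}[Waves]
A \emph{wave} is a solution of \eqref{eq:problem} with the following regularity. The surface is a continuous injective curve $t\mapsto(x(t),y(t))$ in $\{y>-d\}$, with $x(t)\to\pm\infty$ as $t\to\pm\infty$, and $S\cap\{y<0\}$ is locally a $C^1$ curve. The stream function belongs to $C^2(\Omega)\cap C(\overline\Omega)$, and $\nabla\psi$ is bounded and extends continuously to $\overline\Omega$. The wave is \emph{nontrivial} if $S$ is not a horizontal line.
\end{definition}

The surface may overhang, and nothing is assumed about the set of stagnation points. The \emph{air} is the component of $\R^2\setminus S$ that contains $\{y>0\}$, and $A$ denotes its intersection with $\{y<0\}$. We extend $\psi$ by zero to the air, which makes it Lipschitz. By the \emph{branches} of $S$ at a point we mean two short arcs of $S$, one on each side of the point and not containing it. Together with the point, they make up all of $S$ in a small disc.

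\subsection{The trivial solution}
Let $U=U(y)$ solve
\begin{equation}\label{eq:U}
U''+\gamma(U)=0,\qquad U(0)=U'(0)=0.
\end{equation}
This is the parallel flow whose surface $\{y=0\}$ is at rest. It satisfies $(U')^2+2\Gamma(U)=0$ and $U=-\gamma(0)y^2/2+O(y^4)$, and it vanishes identically if $\gamma(0)=0$. For $y\le0$ we write
\[
v\coloneqq\psi-U.
\]

\subsection{Estimates near a stagnation point}
From here through Section~\ref{sec:local}, the origin is a stagnation point, and \eqref{eq:pde} is used only near the origin. All statements refer to a sufficiently small disc about this point, in which test functions are compactly supported. Positive constants $C$ and $c_0$ may depend on the wave. We write $\mc B_r(z)$ for discs, $\mc B_r=\mc B_r(0)$ and $D_r=\mc B_r\cap\{y<0\}$.

Let $\mu$ be the measure $-\partial_n\psi\dd s$ on $S\cap\{y<0\}$, where $n$ is the outer normal and $s$ is arc length. Then $|\mu|=(2|y|)^{1/2}\dd s$. The sign of $\mu$ is that of $\psi$ next to $S$, and it is constant along any arc without stagnation points.

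\begin{lemma}[Basic estimates]\label{lem:basic}
\leavevmode
\begin{enumerate}[(i)]
\item We have $|\nabla\psi|\le C|y|^{1/2}$, and hence $|\psi|\le C|y|^{3/2}$.
\item The measure $\mu$ is finite, $\Delta\psi+\gamma(\psi)\one_\Omega=\mu$, and for Lipschitz $\varphi\ge0$,
\begin{equation}\label{eq:kato}
\int\varphi\dd|\mu|\le-\int\nabla|\psi|\cdot\nabla\varphi+C\int_\Omega\varphi.
\end{equation}
\item For Lipschitz vector fields $\mathbf X$,
\begin{equation}\label{eq:momentum}
\int_\Omega\Big(\big(|\nabla\psi|^2-2\Gamma(\psi)\big)\dv\mathbf X-2\nabla\psi\cdot D\mathbf X\nabla\psi-2\dv(y\mathbf X)\Big)=0.
\end{equation}
\item If $z_0\in S$ and $0<\rho\le|y_0|/2$, then $\sup_{\mc B_\rho(z_0)}|\psi|\ge c_0\rho|y_0|^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
A directional derivative $\partial_e\psi$ has a bounded Laplacian in $\Omega$, and is at most $(2|y|)^{1/2}$ on $S$. Fix a small $R$, let $|x_0|<R/2$, and put $b=C(|y|^{1/2}+(x-x_0)^2)$. For large $C$, the function $\partial_e\psi-b$ is subharmonic in $\Omega\cap\mc B_R$ and nonpositive on its boundary. Evaluation at $x=x_0$ gives (i).

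For test functions supported in $\{y<0\}$, the equation in (ii) is Green's formula. Inequality \eqref{eq:kato} follows from Kato's inequality in $\Omega$, because $\psi$ has one sign near each point of $S\cap\{y<0\}$. The integrand in \eqref{eq:momentum} is the divergence of
\[
\big(|\nabla\psi|^2-2\Gamma(\psi)-2y\big)\mathbf X-2(\mathbf X\cdot\nabla\psi)\nabla\psi,
\]
which is tangent to $S$ by \eqref{eq:surface}. A general test function can be cut off at distance $\delta$ from $\{y=0\}$. By (i), this produces an error $O(\delta^{1/2})$, and (ii) and (iii) follow.

For (iv), use \eqref{eq:kato} with a standard cutoff for $\mc B_{\rho/2}(z_0)$ in $\mc B_\rho(z_0)$. The smaller disc contains an arc of $S$ of length at least $\rho/2$. Therefore $\rho|y_0|^{1/2}\le C\sup_{\mc B_\rho(z_0)}|\psi|+C\rho^2$, and the last term can be absorbed.
\end{proof}

Testing the equation in (ii) with $\varphi\psi$ gives
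\begin{equation}\label{eq:energy}
\int\big(\varphi|\nabla\psi|^2+\psi\nabla\psi\cdot\nabla\varphi\big)=\int\varphi\gamma(\psi)\psi.
\end{equation}
Subtracting \eqref{eq:U} from the same equation, we also find
\begin{equation}\label{eq:v}
\Delta v+\gamma(U+v)-\gamma(U)=\nu\coloneqq\mu+\gamma(0)\one_A\quad\text{in }\{y<0\},
\end{equation}
with $v=0$ on $\{y=0\}$.

\section{Blow-up and the order of vanishing}\label{sec:blowup}

The Stokes corner flow is given in polar coordinates by
\[
\psi_{\mathrm S}=\tfrac23r^{3/2}\cos\big(\tfrac32(\theta+\tfrac\pi2)\big)\quad\text{for }|\theta+\tfrac\pi2|<\tfrac\pi3,
\]
and by zero elsewhere. Let $\psi^r(z)=r^{-3/2}\psi(rz)$. The next proposition follows the method of \cite{VW11,VW12}. We include the proof because $\psi$ may change sign here.

\begin{proposition}[Blow-up]\label{prop:blowup}
As $r\to0$, one of the following occurs.
\begin{enumerate}[(i)]
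\item The functions $\psi^r$ converge locally uniformly to $\psi_{\mathrm S}$ or to $-\psi_{\mathrm S}$. One branch of $S$ is tangent to each of the rays $\theta=-\pi/6$ and $\theta=-5\pi/6$, and $\mu$ has the same sign on both.
\item The functions $\psi^r$ converge locally uniformly to zero. We have $|y|=o(|z|)$ on $S$, and the negative $y$-axis lies in $\Omega$ near the origin.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathbf X$ approach $z\one_{\mc B_r}$ in \eqref{eq:momentum}, and let $\varphi$ approach $\one_{\mc B_r}$ in \eqref{eq:energy}. For almost every $r$, we obtain
\begin{align*}
r\int_{\partial\mc B_r\cap\Omega}(|\nabla\psi|^2+2|y|)&=2r\int_{\partial\mc B_r}(\partial_r\psi)^2+6\int_{\mc B_r\cap\Omega}|y|+O(r^{7/2}),\\
\int_{\mc B_r}|\nabla\psi|^2&=\int_{\partial\mc B_r}\psi\,\partial_r\psi+O(r^{7/2}).
\end{align*}
Hence the bounded function
\[
W(r)=r^{-3}\int_{\mc B_r\cap\Omega}(|\nabla\psi|^2+2|y|)-\frac32r^{-4}\int_{\partial\mc B_r}\psi^2
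\]
satisfies $W'=2r^{-3}\int_{\partial\mc B_r}(\partial_r\psi-3\psi/(2r))^2+O(r^{-1/2})$. The first term is therefore integrable. The family $\psi^r$ is precompact by Lemma~\ref{lem:basic}(i), and it follows that each of its limits $\psi_*$ is homogeneous of degree $3/2$.

Such a limit vanishes for $y\ge0$ and is harmonic where it is nonzero. If $\psi_*\ne0$, it is thus a multiple of a rotation of $\psi_{\mathrm S}$. Neither side of its sector is horizontal, since $|\nabla\psi_*|\le C|y|^{1/2}$. By Lemma~\ref{lem:basic}(iv), the curves $S/r$ accumulate only on these sides and on $\{y=0\}$. Along a subsequence, $\one_{\Omega/r}$ therefore converges to a constant $\chi\in\{0,1\}$ in each of the two remaining sectors of the lower half-plane. The gradients converge in $L^2_{\mathrm{loc}}$ by \eqref{eq:energy}. Passing to the limit in \eqref{eq:momentum}, we find $|\nabla\psi_*|^2=2|y|(1-\chi)$ on each side. Since $|\nabla\psi_*|$ is a nonzero multiple of $|z|^{1/2}$ in the sector, this forces $\chi=0$ and $\psi_*=\pm\psi_{\mathrm S}$. The set of limits is connected, so $\psi^r$ converges.

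Suppose that the limit is $\pm\psi_{\mathrm S}$. Near the origin, $S$ lies in arbitrarily thin cones about the two half-axes and the two inclined rays. Each branch is connected, and so stays in one cone. The inclined cones separate fluid from air, and must contain one branch each. The rescaled measures $\mu$ converge weakly to $\pm\Delta\psi_{\mathrm S}$, which gives the statement about signs.

Suppose that the limit is zero. Then $|y|=o(|z|)$ on $S$ by Lemma~\ref{lem:basic}(iv). If the negative $y$-axis lies in the air near the origin, then $|y|=o(|x|)$ also in $\overline\Omega$. Let $H(s)=o(s)$ be the largest value of $|y|$ among nearby points of $\overline\Omega$ with $|x|=s$, or zero if there are none. It is attained on $S$, and $I(s)=\int_0^sH^{1/2}$ is positive for $s>0$. Letting $\varphi$ approach $\one_{\{|x|<s\}}$ on this part of $\overline\Omega$ in \eqref{eq:kato}, we get
\[
I(s)\le CH(s)^{3/2}+C\int_0^sH
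\]
for almost every $s$. The last term can be absorbed, so $I\le C(I')^3$. This gives $I(s)\ge c_0s^{3/2}$, which contradicts $H(s)=o(s)$.
\end{proof}

\subsection{Degenerate points}
For the rest of this section we assume that case (ii) holds. Define
\[
h(r)\coloneqq\max\{|y|:z\in\overline{D_r}\setminus\Omega\}.
\]
By moving along circles towards the negative $y$-axis, we see that a positive maximum is attained on $S$. In particular, $h(r)=o(r)$. The next lemma shows that $h$ is quadratically small in $v$.

\begin{lemma}[Depth of the surface]\label{lem:depth}
For $0<\rho\le r$,
\begin{equation}\label{eq:depth}
h(r)^{1/2}+\sup_{D_r}\frac{|v|}{|y|}\le C\rho^{-2}\|v\|_{L^2(D_{r+\rho})}.
\end{equation}
Moreover,
\begin{equation}\label{eq:mass}
|\nu|(D_r)\le Crh(r)^{1/2},\qquad\int_{D_r}|y|^{1/2}\dd|\nu|\le Crh(r).
\end{equation}
\end{lemma}

\begin{proof}
Put $E=\|v\|_{L^2(D_{r+\rho})}$, let $r\le s<t\le r+\rho$, and write $\delta=t-s$. Outside $\Omega$ we have $|v|=|U|\le Cy^2$. For a large constant $C_1$, the function
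\[
f=\big(|v|-C_1h(t)\sin(\sqrt L|y|)\big)^+
\]
therefore vanishes in $D_t\setminus\Omega$. It satisfies $\Delta f+Lf\ge0$ where it is positive, and hence in all of $D_t$, and it vanishes on $\{y=0\}$. The local maximum principle and a barrier at the flat boundary give $f\le C\delta^{-2}E|y|$ in $D_{s+\delta/2}$. Thus
\begin{equation}\label{eq:barrier}
|v|\le C\big(h(t)+\delta^{-2}E\big)|y|\quad\text{in }D_{s+\delta/2}.
\end{equation}

If $h(s)>0$, choose $z_0\in S\cap\overline{D_s}$ with $|y_0|=h(s)$, and let $\varrho=\min\{h(s),\delta\}/4$. In $\mc B_{2\varrho}(z_0)$ we have $|U'|\le Ch(s)$ and $|\nabla v|\le Ch(s)^{1/2}$. By Lemma~\ref{lem:basic}(iv), the oscillation of $v$ in $\mc B_\varrho(z_0)$ is at least $c_0\varrho h(s)^{1/2}$. After decreasing $c_0$, it follows that $|v|\ge c_0\varrho h(s)^{1/2}$ on a disc of radius $c_0\varrho$ in $\mc B_{2\varrho}(z_0)$. We compare this with \eqref{eq:barrier} if $h(s)\le\delta$, and with the definition of $E$ otherwise. In both cases,
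\[
h(s)^{1/2}\le Ch(t)+C\delta^{-2}E\le\tfrac18h(t)^{1/2}+C\delta^{-2}E.
\]
Iteration along the radii $r+(1-2^{-j})\rho$, $j\ge1$, gives $h(r+\rho/2)^{1/2}\le C\rho^{-2}E$. Together with \eqref{eq:barrier}, this proves \eqref{eq:depth}.

For \eqref{eq:mass}, apply \eqref{eq:kato} to a cutoff for the rectangle $\{|x|\le r,\ |y|\le h(r)\}$ in its double, and use Lemma~\ref{lem:basic}(i). The area of $A\cap D_r$ is at most $2rh(r)$.
\end{proof}

We can now prove an analogue of the Hartman--Wintner theorem \cite{HW} for \eqref{eq:v}. The measure $\nu$ is as large as $v$ itself, but it lies so close to the Dirichlet boundary that its effect is quadratic.

\begin{proposition}[Order of vanishing]\label{prop:order}
Either $v$ vanishes near the origin, or there are an integer $k\ge2$ and a constant $c\ne0$ such that
\begin{equation}\label{eq:expansion}
v=c\im z^k+o(|z|^k).
\end{equation}
In the latter case,
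\begin{equation}\label{eq:bounds}
h(r)\le Cr^{2k-2},\qquad|v|\le C|y||z|^{k-1},\qquad|\nabla v|\le C|z|^{k-1}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\|f\|_r$ be the $L^2(-\pi,0)$-norm of $\theta\mapsto f(re^{i\theta})$. Fix a small $R$, and multiply $v$ by a cutoff that equals one on $\mc B_R$. The Laplacian of the product is a finite measure $\sigma_0$ on the lower half-plane, and we set $\sigma=(|y|/|z|)^{1/2}|\sigma_0|$. By \eqref{eq:v},
\begin{equation}\label{eq:sigma}
\sigma\le(|y|/|z|)^{1/2}|\nu|+L|v|\quad\text{in }D_R.
\end{equation}
In $D_R$, the function $v$ is the potential of $\sigma_0$ for the Green function
\[
G(re^{i\theta},se^{i\phi})=-\frac1\pi\sum_{j\ge1}\frac1j\Big(\frac{\min\{r,s\}}{\max\{r,s\}}\Big)^j\sin j\theta\sin j\phi
\]
of the half-plane. For $j\le N$, subtract $(r/s)^j$ from the $j$th power in this sum. All the resulting factors are bounded in modulus by $\min\{(r/s)^N,(r/s)^{N+1}\}$. Moreover, $\sum_jj^{-2}\sin^2j\phi\le C|\sin\phi|$. If $\int|z|^{-N}\dd\sigma<\infty$, then Parseval's identity and Minkowski's inequality show that there are constants $c_j$ with
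\begin{equation}\label{eq:taylor}
\Big\|v-\sum_{j=1}^Nc_j\im z^j\Big\|_r\le C_0\int\min\Big\{\frac{r^N}{|z|^N},\frac{r^{N+1}}{|z|^{N+1}}\Big\}\dd\sigma,\qquad r\le R.
\end{equation}
Here $C_0$ is an absolute constant.

\emph{Step 1: a first improvement.} The function $e(r)=\sup_{s\le r}s^{-3/2}\|v\|_s$ tends to zero with $r$. By Lemma~\ref{lem:depth} and \eqref{eq:sigma},
\[
\sigma(D_r\setminus D_{r/2})\le Cr^{3/2}\big(e(2r)^2+r^2\big).
\]
So \eqref{eq:taylor} applies with $N=1$. Its right-hand side is $O(r^{3/2})$, whence $c_1=0$. For the decreasing sequence $e_j=e(2^{-j}R)$, we obtain
\[
e_j\le C2^{-j/2}+C\sum_{i\le j}2^{-(j-i)/2}e_i^2.
\]
Since $e_i\to0$, the numbers $b_j=2^{j/4}e_j$ satisfy $b_j\le C+\frac12\max_{i\le j}b_i$. They are therefore bounded, and $\|v\|_r=O(r^{7/4})$.

\emph{Step 2: iteration.} Suppose that $\|v\|_r=O(r^\tau)$ with $\tau=7/4+j/5$ and $j\ge0$; note that such numbers are never integers. Then $h(r)=O(r^{2\tau-2})$, and
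\[
\sigma(D_r\setminus D_{r/2})=O(r^{2\tau-3/2}+r^{\tau+2})=O(r^{\tau+1/4}).
\]
With $N=\lfloor\tau+1/5\rfloor$, the right-hand side of \eqref{eq:taylor} is $O(r^{\tau+1/5})$. Either all the $c_j$ vanish and we can repeat the argument, or $\|v-c\im z^k\|_r=o(r^k)$ for some $k\ge2$ and $c\neq0$.

In the second case, Lemma~\ref{lem:depth} gives the first two bounds in \eqref{eq:bounds}. The third follows from Lemma~\ref{lem:basic}(i) if $|y|\le2h(2|z|)$, and otherwise from the interior gradient estimate in $\mc B_{|y|/2}(z)\subset\Omega$. The functions $r^{-k}v(rz)$ are thus uniformly Lipschitz, and \eqref{eq:expansion} follows.

\emph{Step 3: unique continuation.} If the iteration does not stop, then $Q_\tau=\sup_{r\le R}r^{-\tau}\|v\|_r$ is finite for every $\tau$, and \eqref{eq:taylor} holds for every $N$ with all $c_j=0$. Let $\tau\ge3$ be an integer. Lemma~\ref{lem:depth} with $\rho=r/\tau$ gives
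\[
\int_{D_r}|y|^{1/2}\dd|\nu|\le C\tau^4Q_\tau^2r^{2\tau-1},\qquad r\le R/2.
\]
Take $N=2\tau-2$ in \eqref{eq:taylor}. Using \eqref{eq:sigma} in $D_{R/2}$ and integrating by parts in $r$, we find
\[
Q_{2\tau-2}\le C_0\int|z|^{2-2\tau}\dd\sigma\le C(2/R)^{2\tau-2}+C_0LR^2Q_{2\tau-2}+C\tau^5Q_\tau^2,
\]
with constants independent of $\tau$. The middle term can be absorbed because $R$ is small. Let $\tau_j=2^j+2$ and $q_j=\max\{Q_{\tau_j},(2/R)^{\tau_j}\}$. Then $q_{j+1}\le C32^jq_j^2$, so $2^{-j}\log q_j$ is bounded. Hence $\|v\|_r\le(Cr)^{\tau_j}$ for all $j$, and $v$ vanishes near the origin.
\end{proof}

\section{Local description of the surface}\label{sec:local}

Assume now that \eqref{eq:expansion} holds. Just beneath the surface there is then a current of approximate velocity
\[
a(x)\coloneqq ckx^{k-1},
\]
and \eqref{eq:surface} suggests that $y\approx-a(x)^2/2$ on $S$. This does not follow from \eqref{eq:bounds}. The current supports stationary waves with length and height of order $a(x)^2$, and these could reach the stagnation level. Formally, such waves grow as the current slows down \cite{LHS}, while there is no room for them at the origin. We turn this observation into a proof.

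It suffices to consider $x>0$. For small $r$, set
\[
\varepsilon=r^{k-1},\qquad\lambda=a(r)^2,
\]
so that $\lambda$ is a multiple of $\varepsilon^2$, and $\varepsilon^2=o(r)$. In $D_{4r}$, the measure $\nu$ is supported in a layer $\{|y|\le C\varepsilon^2\}$, and its total variation is $O(r\varepsilon)$.

\subsection{The flow force}
Let $v_0$ be the solution of
\[
\Delta v_0+\gamma(U+v_0)-\gamma(U)=0\ \text{ in }D_{4r},\qquad v_0=v\ \text{ on }\partial D_{4r},
\]
which exists by the contraction principle when $r$ is small. By the maximum principle, $|v_0|\le C\varepsilon|y|$, and $r^{-k}v_0(rz)\to c\im z^k$ uniformly on $D_4$. Both $f=v_0$ and $f=\partial_xv_0$ satisfy $|\Delta f|\le L|f|$ and vanish on $\{y=0\}$. Their rescalings therefore converge in $C^1(\overline{D_3})$. In any layer $|y|=o(r)$ of $D_{3r}$, this gives
\begin{equation}\label{eq:v0}
\nabla v_0=(0,a)+o(\varepsilon),\qquad v_0=(a+o(\varepsilon))y,\qquad\partial_xv_0=(a'+o(\varepsilon/r))y.
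\end{equation}

Write $\psi_0=U+v_0$ and $w=\psi-\psi_0$. Then
\begin{equation}\label{eq:w}
\Delta w+\gamma(\psi)-\gamma(\psi_0)=\nu\ \text{ in }D_{4r},\qquad w=0\ \text{ on }\partial D_{4r}.
\end{equation}
We use \eqref{eq:bounds} in the layer $\{|y|\le C\varepsilon^2\}$, and the maximum principle and interior estimates below it, to obtain
\begin{equation}\label{eq:wbounds}
|w|\le C\varepsilon^3,\qquad|\nabla w|\le\frac{C\varepsilon^3}{\varepsilon^2+|y|}\qquad\text{in }D_{3r}.
\end{equation}
In particular, uniformly for $0<x\le2r$,
\begin{equation}\label{eq:log}
\int_{-r}^0|w||\nabla w|\dd y\le C\varepsilon^6\log(r/\varepsilon^2)=o(r\varepsilon^4).
\end{equation}
Fix a cutoff $\zeta$ with $0\le\zeta\le1$, supported in $(-1,1)$ and equal to one near zero. The flow force relative to $\psi_0$ is
\[
K(x)\coloneqq\int_{-r}^0\zeta(y/r)\big(2|y|\one_A+w_x^2-w_y^2\big)\dd y.
\]
For a uniform irrotational current with a flat surface, it would equal $-a^4/4$.

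\begin{lemma}[Flow force]\label{lem:force}
We have
\[
\limsup_{r\to0}\lambda^{-3}\int_r^{r+\lambda}K\dd x\le-\frac14.
\]
\end{lemma}

\begin{proof}
Fix $\delta\in(0,1/4)$; the $o$-terms below may depend on $\delta$. Let $g$ be the piecewise linear function that rises from zero to one on $[\delta r,2\delta r]$, falls back to zero on $[r,r+\lambda]$, and is otherwise constant. Put $\varphi=g(x)\zeta(y/r)$.

\emph{Horizontal momentum.} Consider the symmetric form
\[
\mc Q(f_1,f_2)=\int_{\{y<0\}}\big((f_{1y}f_{2y}-f_{1x}f_{2x})\varphi_x-(f_{1x}f_{2y}+f_{1y}f_{2x})\varphi_y\big).
\]
With $\mathbf X=(\varphi,0)$, identity \eqref{eq:momentum} reads
\[
\mc Q(\psi,\psi)+2\int\varphi\gamma(\psi)\psi_x-2\int_A|y|\varphi_x=0.
\]
The function $\psi_0$ is $C^2$ up to $\{y=0\}$, and $\psi_{0x}$ vanishes there. Integration by parts therefore gives $\mc Q(\psi_0,f)=\int\varphi(\psi_{0x}\Delta f+f_x\Delta\psi_0)$ for $f=\psi_0$ and for $f=w$. Expanding $\psi=\psi_0+w$ and using \eqref{eq:w}, we obtain
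\[
\mc Q(w,w)-2\int_A|y|\varphi_x+2\int\varphi\,\partial_xv_0\dd\nu+2\int\varphi w_x\big(\gamma(\psi)-\gamma(\psi_0)\big)=0.
\]
The last term is $o(\varepsilon^4)$ by \eqref{eq:log}, and the part of $\mc Q(w,w)$ that contains $\varphi_y$ is $O(\varepsilon^6/r)=o(\varepsilon^4)$. On the support of $\nu$ we have $w=-U-v_0$, so \eqref{eq:v0} gives $\partial_xv_0=-(k-1)w/x+o(\varepsilon^3/r)$ there. Thus
\begin{equation}\label{eq:horizontal}
\int Kg'\dd x=-2(k-1)\int\frac{\varphi w}{x}\dd\nu+o(\varepsilon^4).
\end{equation}

\emph{Energy.} Test \eqref{eq:w} with $\varphi w/x$, and use \eqref{eq:log} and $\int|g'|=2$. Since $|\nabla w|^2=a^2+o(\varepsilon^2)$ in $A$, and $A\cap D_{3r}$ has area $O(r\varepsilon^2)$, we find
\begin{equation}\label{eq:kinetic}
-\int\frac{\varphi w}{x}\dd\nu=\int\frac\varphi x|\nabla w|^2+o(\varepsilon^4)\ge\int_A\frac{ga^2}{x}+o(\varepsilon^4).
\end{equation}

\emph{Vertical momentum.} The function $g_1=ga^2/x$ has supremum and total variation $O(\varepsilon^2/r)$. Let $\varphi_1=g_1(x)\zeta(y/\varepsilon^{3/2})$. With $\mathbf X=(0,\varphi_1)$, identity \eqref{eq:momentum} becomes
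\[
2\int_Ag_1=\int\Big(\big(\psi_y^2-\psi_x^2+2\Gamma(\psi)\big)\varphi_{1y}+2\psi_x\psi_y\varphi_{1x}\Big).
\]
On the support of $\varphi_1$ we have $|\nabla\psi|\le C\varepsilon$ and $\Gamma(\psi)=o(\varepsilon^2)$. Where $y<0$ and $\varphi_{1y}\ne0$, we have $\nabla\psi=(0,a)+o(\varepsilon)$ by \eqref{eq:v0} and \eqref{eq:wbounds}. Therefore
\begin{equation}\label{eq:vertical}
2\int_A\frac{ga^2}{x}=\int\frac{ga^4}{x}\dd x+o(\varepsilon^4).
\end{equation}

As $(a^4/4)'=(k-1)a^4/x$, equations \eqref{eq:horizontal}--\eqref{eq:vertical} yield
\[
\int\big(K+\tfrac14a^4\big)g'\dd x\ge o(\varepsilon^4).
\]
The mean of $K+a^4/4$ over $[r,r+\lambda]$ is thus at most its mean over $[\delta r,2\delta r]$, up to $o(\varepsilon^4)$. For $x$ in the latter interval and small $r$, the depth of $A$ is at most $C\delta^2\varepsilon^2$, and $|\nabla w|\le C\min\{\delta\varepsilon,\varepsilon^3/|y|\}$. Indeed, the bound $C\delta\varepsilon$ follows from \eqref{eq:bounds} and the convergence of $v_0$ when $|y|\le\delta r$, and from \eqref{eq:wbounds} otherwise. Hence $K+a^4/4\le C\delta\varepsilon^4$ on this interval, with $C$ independent of $\delta$. Let $r\to0$ and then $\delta\to0$.
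\end{proof}

\subsection{Short waves}
We now zoom in on the point $(r,0)$ at the scale of the possible short waves. The function $\Phi$ in the next proof is a deep-water version of the flow force flux function from \cite{KLW}.

\begin{lemma}[No short waves]\label{lem:short}
As $r\to0$,
\[
\Psi_r(X,Y)\coloneqq\frac{\psi(r+\lambda X,\lambda Y)}{\lambda a(r)}\longrightarrow\min\{Y+\tfrac12,0\}
\]
locally uniformly.
\end{lemma}

\begin{proof}
By \eqref{eq:momentum} with horizontal $\mathbf X$, there is a Lipschitz function $F$ near the origin with
\[
F_x=2\psi_x\psi_y,\qquad F_y=\big(\psi_y^2-\psi_x^2-2\Gamma(\psi)-2y\big)\one_\Omega,
\]
and $F=0$ for $y\ge0$. It is locally constant in the air, and hence along $S\cap\{y<0\}$. By continuity it vanishes on both branches of $S$, and then at all nearby points outside $\Omega$. In $\Omega$ we have $\Delta F=-2-4\gamma(\psi)\psi_y$. For $Y\le0$, define
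\[
\Phi_r=\lambda^{-2}F(r+\lambda X,\lambda Y)-2\Psi_r+(Y+\tfrac12)^2,\qquad W_r=\frac{w(r+\lambda X,\lambda Y)}{\lambda a(r)}.
\]
Locally uniformly, $W_r-\Psi_r+Y$ and its gradient tend to zero by \eqref{eq:v0}. A direct calculation, in the fluid and in the air, now gives
\begin{equation}\label{eq:Phi}
\partial_Y\Phi_r=W_{rY}^2-W_{rX}^2-2|Y|\one_A+o(1),\qquad\partial_X\Phi_r=2W_{rX}W_{rY}+o(1).
\end{equation}
In the fluid, $\Delta\Psi_r$ and $\Delta\Phi_r$ are locally $O(\varepsilon)$. By \eqref{eq:wbounds}, $|W_r|\le C$ and $|\nabla W_r|\le C/(1+|Y|)$.

Along a subsequence of any sequence $r\to0$, the functions $\Psi_r$ and $\Phi_r$ converge locally uniformly to limits $\Psi$ and $\Phi$. We may also assume that the rescalings of $\{y\le0\}\setminus\Omega$ converge, in the local Hausdorff sense, to a closed set $E$. Then $\{Y=0\}\subset E\subset\{-C\le Y\le0\}$. Both limits are harmonic in $\{Y<0\}\setminus E$, and
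\[
\Psi=0,\qquad\Phi=(Y+\tfrac12)^2\qquad\text{on }E.
\]
The function $W=\Psi-Y$ is bounded, and so is $\Phi$ by \eqref{eq:Phi}. The maximum principle gives $\Phi\ge0$.

On the other hand, integration of \eqref{eq:Phi} shows that
\[
\lambda^{-2}K(r+\lambda X)=\Phi_r(X,-T)-\tfrac14+O(1/T)+o(1)
\]
for large fixed $T$ and almost every $X\in(0,1)$. Since $|\Phi_X|\le C/Y^2$, Lemma~\ref{lem:force} implies $\Phi(0,-T)\le C/T$. Below a horizontal line beneath $E$, the function $\Phi$ is therefore the Poisson integral of a nonnegative function with finite integral $M$. Differentiating the Poisson kernel, we get $Y^2\Phi_Y(0,Y)\to M/\pi$ as $Y\to-\infty$. Below this line we also have
\[
\Phi_Y+i\Phi_X=(W_Y+iW_X)^2.
\]
If $M>0$, then $W_Y(0,Y)^2\ge c_0/Y^2$ for large $|Y|$, which contradicts the boundedness of $W$. So $M=0$.

It follows that $\Phi=0$, and that $W$ is constant, in the component $G$ of $\{Y<0\}\setminus E$ that contains $\{Y<-C\}$. Since $\partial G\subset E$, we have $Y=-1/2$ on $\partial G$. Hence $G=\{Y<-1/2\}$, and $\Psi=Y+1/2$ there. In the strip above $G$, the maximum principle gives $\Psi=0$.
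\end{proof}

\begin{theorem}[Local description]\label{thm:local}
Let the origin be a stagnation point on the surface of a wave, where \eqref{eq:pde} need only hold near the origin. Then exactly one of the following occurs.
\begin{enumerate}[(i)]
\item \emph{Stokes corner:} $\psi=\pm\psi_{\mathrm S}+o(|z|^{3/2})$, and the surface has one branch on each side of the $y$-axis, with $y=-(1+o(1))|x|/\sqrt3$. The sign of $\psi$ is the same next to both branches.
\item \emph{Rounded crest:} There are an integer $k\ge2$ and $c\ne0$ such that $\psi=U(y)+c\im z^k+o(|z|^k)$ for $y\le0$. The surface has one branch on each side of the $y$-axis, with
\[
y=-\tfrac12(ck)^2x^{2k-2}(1+o(1)).
\]
Next to each branch, $\psi$ has the sign that $c\im z^k$ has just below the corresponding half-axis.
\item \emph{Still surface:} Near the origin, $S=\{y=0\}$ and $\psi=U$.
\end{enumerate}
If \eqref{eq:pde} holds throughout $\Omega$ and the wave is nontrivial, then (iii) does not occur. The stagnation points on the surface are then isolated.
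\end{theorem}

\begin{proof}
Proposition~\ref{prop:blowup} gives (i), unless Proposition~\ref{prop:order} applies. If $v$ vanishes near the origin, then so does $h$ by \eqref{eq:depth}, and we have (iii).

Assume \eqref{eq:expansion}. Near the origin, $|y|\le Ca(x)^2$ on $S$. By Lemmas~\ref{lem:short} and~\ref{lem:basic}(iv), the quotient $y/a(x)^2$ can only accumulate at $0$ and $-1/2$ as $z\to0$ on $S$. On each of the two branches it is continuous, and $x$ has a fixed sign, so it converges along each branch. By Lemma~\ref{lem:short}, the rescaled measures $\mu/a(r)$ converge weakly to minus arc length on $\{Y=-1/2\}$. There is therefore a branch in $\{x>0\}$ along which the limit is $-1/2$, and on which $\mu$ has the sign of $-a(x)$. The same argument applies for $x<0$. This accounts for both branches and proves (ii).

Finally, if (iii) holds and \eqref{eq:pde} is satisfied everywhere, then $|\Delta v|\le L|v|$ in $\Omega$, and $v=0$ there by unique continuation. On $S$ we then have $U=0$, and so $-2y=(U')^2=-2\Gamma(U)=0$.
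\end{proof}

\begin{example}[Local solutions]\label{ex:local}
Every $k\ge2$ occurs locally. Take $\gamma=-1$ and the curve $y=-x^{2k-2}/2$, and solve \eqref{eq:pde} with the analytic Cauchy data $\psi=0$ and $\partial_n\psi=-x^{k-1}$. If $k$ is odd, then $\psi_y\le0$ on the curve and $\psi_{yy}(0)=1$. Hence $\psi>0$ and $\psi_y<0$ beneath the curve, near the origin. The Stokes conjecture is thus false as a local statement, even for unidirectional flows with constant vorticity.
\end{example}

\section{The Stokes conjecture}\label{sec:stokes}

We now bring in the bed. The maximum principle will be used in the following form. Let $G$ be an open subset of a horizontal strip, and let $t\in C^2(G)\cap C(\overline G)$ be bounded, with $\Delta t+\mathbf b\cdot\nabla t\ge0$ for a bounded field $\mathbf b$. If $t\le0$ on $\partial G$, then $t\le0$ in $G$. To see this, note that $t+\delta e^{Cy}-\delta'(1+x^2)^{1/2}$ has no interior maximum when $C$ is large and $0<\delta'\ll\delta$.

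We also need a topological observation. At a rounded crest, every ray into the lower half-plane starts in $\Omega$.

\begin{lemma}[Enclosure]\label{lem:enclosure}
Let $\ell_1,\ell_2,\ell_3\subset\Omega$ be short segments issuing from a rounded crest, in this angular order. Let $N\subset\Omega$ be a connected set that contains $\ell_2$. If $N$ is disjoint from $\ell_1$, from $\ell_3$, and from a path in $\Omega$ joining them, then $N$ is bounded, and $\overline N$ meets $\partial\Omega$ only at the crest.
\end{lemma}

\begin{proof}
The path and parts of $\ell_1$ and $\ell_3$ form a closed curve through the crest. Its winding number vanishes in the air, and near every other point of $\partial\Omega$. Close to the crest it changes by one across $\ell_1$, so it equals $\pm1$ on $N$.
\end{proof}

\begin{theorem}[Stokes conjecture]\label{thm:stokes}
Let $\gamma$ be Lipschitz, and consider a nontrivial wave that satisfies one of the following conditions:
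\begin{enumerate}[(a)]
\item The flow is unidirectional, that is, $\psi_y\ne0$ in $\Omega$.
\item The wave is periodic, and $\nabla\psi\ne0$ in $\Omega$.
\item The wave is periodic, and $\operatorname{ess\,sup}\gamma'<\pi^2/d^2$.
\end{enumerate}
Then every stagnation point on the surface is a Stokes corner.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:local}, we may suppose for a contradiction that the origin is a rounded crest. The lower half-plane is divided into $k$ sectors in which $c\im z^k$ alternates in sign, and near the origin $v$ has the corresponding sign on the bisector of each. We are free to replace $\psi$ by $-\psi$ and $\gamma(p)$ by $-\gamma(-p)$.

\emph{Cases (a) and (b).} We first claim that, after such a change of sign,
\begin{equation}\label{eq:nostag}
0<\psi<m\ \text{ in }\Omega,\qquad\inf_{\{\delta\le\psi\le m-\delta\}}|\nabla\psi|>0\ \text{ for small }\delta>0.
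\end{equation}
In case (b) there are no interior extrema, and the claim follows by compactness. In case (a) we take $\psi_y<0$, so that $\psi$ decreases from $m$ to $0$ along each vertical line. The set $\{\delta\le\psi\le m-\delta\}$ has a positive distance from $\partial\Omega$. It meets each vertical line in a segment, which contains a point where $-\psi_y\ge(m-2\delta)/d$. Since $|\Delta\psi_y|\le L|\psi_y|$, Harnack's inequality along these segments proves \eqref{eq:nostag}. The flow of $\nabla\psi/|\nabla\psi|^2$ now shows that $\Omega$ is the product of any level curve of $\psi$ with $(0,m)$. In particular, the level curves are connected.

As $\psi>0$, both outer sectors are positive by Theorem~\ref{thm:local}(ii), and so $k\ge3$. Let $\ell_1,\ell_2,\ell_3$ be short segments of the first three bisectors. Then $v>0$ on $\ell_1$ and $\ell_3$, while $0<\psi<U$ on $\ell_2$. This forces $\gamma(0)<0$. Let $p_1\in(0,m]$ be maximal with $\Gamma<0$ on $(0,p_1)$, and define
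\[
H(p)=-\int_0^p\frac{\mathrm dp'}{\sqrt{-2\Gamma(p')}},\qquad t=y-H(\psi)\quad\text{where }0\le\psi<p_1.
\]
The function $H$ is the inverse of $U$, so $t$ has the same sign as $v$ near the origin. From $H''=\gamma(H')^3$ we obtain
\begin{equation}\label{eq:t}
\Delta t=\gamma(\psi)H'(\psi)\big(2t_y-|\nabla t|^2\big).
\end{equation}
This is a linear equation with bounded drift wherever $\psi$ stays in a compact subset of $(0,p_1)$.

Next, we choose $p_2\in(0,p_1)$ such that at each point of $\Sigma=\{\psi=p_2\}$,
\begin{equation}\label{eq:Sigma}
t>0\qquad\text{or}\qquad|H'(p_2)||\nabla\psi|>1.
\end{equation}
If $p_1<m$, then $|H'|\to\infty$ at $p_1$, and \eqref{eq:nostag} gives the second inequality for $p_2$ close to $p_1$. If $p_1=m$ and $H(m-)<-d$, then the first inequality holds as soon as $H(p_2)<-d$. The remaining case, $p_1=m$ and $H(m-)\ge-d$, is impossible. Indeed, define $H_s$ and $t_s$ by replacing $-2\Gamma$ with $s^2-2\Gamma$. Then $t_s$ satisfies the corresponding equation \eqref{eq:t}, with bounded drift, in all of $\Omega$, and $t_s\le0$ on $\partial\Omega$. Hence $t_s\le0$, and letting $s\to0$ contradicts $t>0$ on $\ell_1$.

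Let $\Omega_2=\{0<\psi<p_2\}$, and shorten the segments so that they lie in $\Omega_2$. For $j=1,3$, let $G_j$ be the component of $\Omega_2\cap\{t>0\}$ that contains $\ell_j$. Its closure contains a point of $\Sigma$ where $t>0$. Otherwise, the maximum principle would apply to $t-\delta$ on $G_j\cap\{t>\delta\}$, where $H(\psi)<-\delta$ keeps $\psi$ away from zero, and this set would be empty for every $\delta>0$. Since $\Sigma$ is a connected curve, $\ell_1$ and $\ell_3$ can be joined by a path in $G_1\cup\Sigma\cup G_3$.

Lemma~\ref{lem:enclosure} therefore applies to the component $N$ of $\Omega_2\cap\{t<0\}$ that contains $\ell_2$. The function $t$ has a negative minimum on $\overline N$. It is not attained in $N$, by the strong maximum principle and because $t=0$ at the origin. So it is attained on $\Sigma$. But by \eqref{eq:Sigma}, $t$ decreases strictly from such a point in the direction $-\nabla\psi$, which leads into $N$. This is a contradiction.

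\emph{Case (c).} We may assume that $\gamma(0)\le0$. Choose $l\in(0,\pi/d)$ with $\gamma'\le l^2$, and let $\beta(y)=\cos(l(y+d/2))$, which is positive on $[-d,0]$. The function $q=v/\beta$ satisfies
\[
\Delta q+2(\beta'/\beta)q_y=\kappa q\quad\text{in }\Omega
\]
for a bounded function $\kappa\ge0$. If $\gamma(0)=0$, then $q$ vanishes on $S$ and is constant on $B$. It has one sign by the maximum principle, contrary to \eqref{eq:expansion}.

Suppose that $\gamma(0)<0$. As long as $U\ge0$, we have
\[
(U'\beta-U\beta')'=\big(l^2U-\gamma(U)\big)\beta>0.
\]
It follows that $U/\beta$ is positive and strictly decreasing on $[-d,0)$. In particular, $q=-U/\beta\le0$ on $S$. By the maximum principle, each component of $\{q>0\}$ has a point of $B$ in its closure where $q>0$. Since $q$ is constant on $B$, the set $\{q>0\}$ is connected. It contains a segment issuing from each rounded crest.

If $\psi$ is positive next to all of $S\cap\{y<0\}$, we find segments $\ell_1,\ell_2,\ell_3$ as before. Lemma~\ref{lem:enclosure} then gives a bounded component of $\{q<0\}$ on whose boundary $q$ vanishes, which is impossible.

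Otherwise, by periodicity, there is an arc $\Sigma$ of $S$ between two consecutive rounded crests, next to some point of which $\psi$ is negative. The sign does not change at a Stokes corner, so $\psi$ is negative next to all of $\Sigma\cap\{y<0\}$. Join the ends of $\Sigma$ by a simple arc in $\{q>0\}$. The two arcs bound a domain $G\subset\Omega$. The minimum of $q$ on $\partial G$, and hence on $\overline G$, is negative and attained at a lowest point $z_0$ of $\Sigma$. The fluid lies below $\Sigma$ at $z_0$, because $\Omega$ is contained in the unbounded component of $\{y<0\}\setminus\Sigma$. Directly beneath $z_0$ we have $\psi<0$, and $U/\beta$ is larger than at $z_0$. So $q<q(z_0)$ at points of $G$, a contradiction.
\end{proof}

\begin{remark}
The extreme periodic and solitary waves in \cite[Corollary~2.2]{KL23} are unidirectional and nontrivial. That corollary allows for an included angle of either $120^\circ$ or $180^\circ$, and Theorem~\ref{thm:stokes} removes the second possibility.
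\end{remark}

\begin{remark}
Condition (c) holds for every periodic wave with constant vorticity. For the equation $\Delta\psi=\alpha\psi$ studied in \cite{EEW,AV}, it reads $\alpha>-\pi^2/d^2$. A bound of the same kind is used in \cite{KK} to exclude small waves on a flow with a still surface. Comparison with the height function of a parallel flow, as in cases (a) and (b), is a standard tool; see for instance \cite{KL23}.
\end{remark}

\section{Waves with rounded crests}\label{sec:example}

We finish by showing that rounded crests occur over a flat bed when critical layers are allowed. In an upper layer we take $\Delta\psi=1$, and look for a surface $y=-b^2/2$ on which $b$ changes sign. This places finitely many conditions on the flow that is imposed from below. They will be met by a lower layer in which sufficiently many modes are resonant.

All function spaces in this section are complex, and elements are called real if their coefficients are. Our maps take real elements to real elements. Fix a small absolute constant $\rho>0$, and give Laurent series in a variable $p$ the algebra norm $\|f\|=\sum_n|f_n|\rho^n$. Let $\mc Y$ consist of the series of finite norm with only positive powers, and let $\mc X=\{\beta\in\mc Y:p\beta'\in\mc Y\}$, with norm $\|p\beta'\|$. Define
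\[
\mc V(b)\coloneqq\tfrac12b^2+b\sqrt{1-2pbb'}.
\]
This is a holomorphic map from the ball $\{\|\beta\|_{\mc X}<2\rho\}$ into $\mc Y$. We write $\Pi_N$ for the projection of $\mc Y$ that deletes the powers $p,\dots,p^N$.

\subsection{The upper layer}

\begin{lemma}[Polynomial data]\label{lem:polynomial}
There are $N\ge1$ and a real $\beta^*$ with $\|\beta^*-p\|_{\mc X}<\rho/2$ such that
\[
\mc V(\beta^*)=\sum_{n=1}^NA_np^n,\qquad A_1,\dots,A_N\ne0,
\]
and such that $\Pi_ND\mc V(\beta^*)\colon\mc X\to\Pi_N\mc Y$ has a bounded right inverse.
\end{lemma}

\begin{proof}
Up to a multiplication operator, which is compact from $\mc X$ to $\mc Y$, the derivative $D\mc V(p)$ is $f\mapsto-p^2(1-2p^2)^{-1/2}pf'$. It is therefore Fredholm. Polynomials are dense in $\mc Y$, so $\Pi_{N_0}D\mc V(\beta)$ is a surjective Fredholm operator for some $N_0$ and all $\beta$ near $p$.

The $n$th coefficient of $\mc V(\beta)$ is $\beta_n$ plus a polynomial in $\beta_1,\dots,\beta_{n-1}$. We can thus choose a real $\beta^0$ near $p$ for which the first $N_0$ coefficients are nonzero. The map $\Pi_{N_0}\mc V$ is a submersion at $\beta^0$. Hence there is a real $\beta^*$, arbitrarily close to $\beta^0$, that it maps to a polynomial $\sum_{N_0<n\le N}A_np^n$ with nonzero coefficients.
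\end{proof}

\begin{lemma}[Upper layer]\label{lem:upper}
For small $\varepsilon>0$ and $\|\beta\|_{\mc X}<2\rho$, there are a Laurent series $V$ and a number $v_c$, both holomorphic in $\beta$, with
\begin{equation}\label{eq:V}
\|V-\mc V(\beta)\|+|v_c|\le C\varepsilon,\qquad|V_{-n}|\le(C\varepsilon^2)^n\quad(n\ge1),
\end{equation}
where $C$ depends only on $\rho$. If $\beta$ is real, then
\begin{equation}\label{eq:upper}
\psi=\tfrac12y^2+v_c+V_0y-\sum_{n\ne0}\frac{V_n}{n}\varepsilon^ne^{-ny}\cos nx
\end{equation}
solves $\Delta\psi=1$ for $C\varepsilon^2<\varepsilon e^{-y}<\rho$, and satisfies \eqref{eq:surface} on a graph $y=-b_0(x)^2/2$. Here $b_0$ is real analytic, even and $2\pi$-periodic, and $b_0=2\varepsilon\beta_1\cos x+O(\varepsilon^2)$ in $C^2$.
\end{lemma}

\begin{proof}
Give Fourier series $G=\sum_nG_ne^{in\xi}$ the algebra norm $\sum_n|G_n|R_1^{|n|}$, where $R_1=\rho/(4\varepsilon)$. For even $G$, put $\eta=-G^2/2$ and
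\[
Z(\xi)=\xi+i\Big(\eta_0+2\sum_{n>0}\eta_ne^{-in\xi}\Big).
\]
When $G$ and $\xi$ are real, $\im Z=\eta$. Let $\mc T(G)$ be the even series that has the same coefficients as $\beta(\varepsilon e^{iZ})$ for $n\ge0$. If $G$ has norm at most $1/2$, then $\varepsilon e^{iZ}$ has norm at most $\rho/2$, and $\mc T(G)$ has norm at most $2\rho$. By Cauchy's estimate, $\mc T$ is a contraction on the ball of radius $2\rho$. Its fixed point $G$ is holomorphic in $\beta$. On the real line, $G=O(\varepsilon)$ and $Z-\xi=O(\varepsilon^2)$, and so $G=2\varepsilon\beta_1\cos\xi+O(\varepsilon^2)$. These estimates hold with any fixed number of derivatives.

In the half-plane $\im\xi<\log R_1$, the function $Z-\xi$ is holomorphic and $O(\rho^2)$. Thus $Z$ has a holomorphic inverse on $\im Z<\log R_1-1$. The series $G-\beta(\varepsilon e^{iZ})$ has only negative frequencies. As a function $b_-$ of $p=\varepsilon e^{iZ}$, it is therefore holomorphic and bounded by $3\rho$ for $|p|>C\varepsilon^2$, and vanishes at infinity. After increasing $C$, we have $|b_-|+|pb_-'|\le C\varepsilon^2/|p|$ there.

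Set $b=\beta+b_-$ and $V=\mc V(b)$. With a larger $C$, this function is holomorphic and bounded by one for $C\varepsilon^2\le|p|<\rho$, and $\|b_-\|+\|pb_-'\|\le C\varepsilon^2$. The estimates for $V$ follow. Choose $v_c$ so that \eqref{eq:upper} vanishes at $(0,\eta(0))$; then $v_c=O(\varepsilon)$.

Now let $\beta$ be real. The curve $Z(\R)$ is a graph of the stated form. On it, $b=G$ is real and $y=-b^2/2$, whence $\mathrm d\bar z/\mathrm dz=1-2i\,\mathrm dy/\mathrm dz=1-2pbb'$. By \eqref{eq:upper},
\[
\psi_y+i\psi_x=y+V(\varepsilon e^{iz})=b\,(\mathrm d\bar z/\mathrm dz)^{1/2}
\]
on the curve. Therefore $|\nabla\psi|^2=b^2=-2y$ and $\mathrm d\psi=\im\big((\psi_y+i\psi_x)\,\mathrm dz\big)=0$ along it.
\end{proof}

\subsection{The lower layer}
We next construct a current on which the wavenumbers $1,\dots,N$ are all resonant and can be detuned independently. Tuning several eigenvalues by means of the vorticity is an idea from \cite{KL18}.

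\begin{lemma}[Resonant current]\label{lem:current}
There are $K\in(N,N+1)$, $d_0>3$, $\delta\in(0,1/2)$, a point $\tau^*\in\R^N$ and smooth functions $u_\tau$ on $[-d_0,0]$, affine in $\tau$, such that the following holds for real $\tau$ near $\tau^*$.
\begin{enumerate}[(i)]
\item We have $u_\tau=1$ on $[-1,0]$ and $u_\tau>0$ on $[-2-2\delta,0]$. Moreover, $u_\tau''=q_\tau u_\tau$, where $q_\tau>-(N+1)^2$, and $q_\tau=-K^2$ on $[-d_0,-2-\delta]$.
\item Let $e_n(s;\tau)$ solve $e''=(n^2+q_\tau)e$, with $e=e^{-ns}$ on $[-1,0]$. Then the map $\tau\mapsto(e_n(-d_0;\tau))_{n=1}^N$ vanishes at $\tau^*$, and its derivative there is invertible.
\end{enumerate}
\end{lemma}

\begin{proof}
The functions $l_n=(K^2-n^2)^{1/2}$ of $K$ have distinct branch points, and so are linearly independent. We can therefore choose $K\in(N,N+1)$ such that $l_1,\dots,l_N$ are rationally independent. Let $q_0$ be smooth, with values in $[-K^2,0]$, equal to zero for $s\ge-2$ and to $-K^2$ for $s\le-2-\delta$. Let $u_0$ solve $u''=q_0u$ with $u=1$ for $s\ge-2$. It is positive on $[-2-2\delta,0]$ if $\delta$ is small. Choose $\chi_j\in C_c^\infty(-2,-1)$ with $\int\chi_je^{-2ns}\dd s=\delta_{jn}$ for $1\le j,n\le N$, and put $u_\tau=u_0+\sum_j\tau_j\chi_j$. Then (i) holds for small $\tau$.

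For $s\le-2-\delta$ we can write $e_n=r_n(\tau)\sin(l_ns+\vartheta_n(\tau))$ with $r_n>0$. At $\tau=0$, the Wronskian $e_n\partial_{\tau_j}e_n'-e_n'\partial_{\tau_j}e_n$ has derivative $\chi_j''e^{-2ns}$ and vanishes at $s=0$. This gives $r_n^2l_n\partial_{\tau_j}\vartheta_n=4n^2\delta_{jn}$, so $\tau\mapsto\vartheta(\tau)$ is a local diffeomorphism. By Kronecker's theorem, there are $d_0>3$ and an arbitrarily small $\tau^*$ with $\vartheta_n(\tau^*)\equiv l_nd_0\pmod\pi$ for all $n\le N$. This proves (ii).
\end{proof}

\begin{theorem}[Rounded crests]\label{thm:example}
There are smooth, even, $2\pi$-periodic solutions of the steady water-wave problem \eqref{eq:euler} over a flat bed, with arbitrarily small amplitude, whose surface is a nonconstant real-analytic graph with a stagnation point at every crest. The vorticity is constant near the surface, and an affine function of $\psi$ near the bed.
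\end{theorem}

\begin{proof}
Let $\Lambda$ be large, $\kappa=1/\Lambda$ and $0<\varepsilon<\rho e^{-\Lambda}$. We use \eqref{eq:upper} for $y\ge-\Lambda$, and place the bed at $y=-\Lambda-d_0$.

\emph{The equation in the lower layer.} Let $\chi_0$ be a cutoff that equals one on $[-1/4,0]$ and vanishes for $s\le-1/2$. Put $u=u_\tau-\kappa s\chi_0$, and let $q=q_\tau+O(\kappa)$ be the smooth function with $u''=qu$. Define $\Psi$ by $\Psi'=-\Lambda u$ and $\Psi(0)=\Lambda^2/2$, so that $\Psi=(s-\Lambda)^2/2$ on $[-1/4,0]$. Let $\chi\in C_c^\infty(-2-2\delta,0)$ equal one on a neighborhood $I$ of $[-2-\delta,-1/4]$. Given a function $\phi(x,s)$, we set $\zeta=\chi\phi/u$, define $\psi$ by
\[
\psi(x,-\Lambda+s+\kappa\zeta)=\Psi(s)+(1-\chi)\phi,\qquad-d_0\le s\le0,
\]
and impose the equation
\begin{equation}\label{eq:lower}
\Delta\psi=\Psi''(s)+q(1-\chi)\phi.
\end{equation}
For $s>-1/4$ this says that $\Delta\psi=1$. For $s<-2-\delta$ it says that $\Delta\psi+K^2\psi$ is constant. For $s\in I$ we have $\psi=\Psi(s)$ and $\Delta\psi=\Psi''(s)$, with $\Psi'\ne0$. So \eqref{eq:lower} makes $\Delta\psi$ locally a smooth function of $\psi$, and real $C^2$ solutions are smooth Euler flows.

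In the variables $(x,s)$, the derivatives $\partial_x$ and $\partial_y$ become $\partial_x-\kappa\zeta_xJ\partial_s$ and $J\partial_s$, where $J=(1+\kappa\zeta_s)^{-1}$. Since $\kappa\Psi'=-u$, the Laplacian of $\Psi(s)$ is
\[
\Psi''+u\Delta\zeta+2u'\zeta_s+O(\kappa)=\Psi''+(\Delta-q)(\chi\phi)+O(\kappa),
\]
with $\Delta$ now taken in $(x,s)$. Thus \eqref{eq:lower} takes the form
\begin{equation}\label{eq:phi}
\Delta\phi-q_\tau\phi=\kappa\,\mc N(\phi,\tau,\kappa).
\end{equation}
Here $\mc N$ is a polynomial in $J$ and the derivatives of $\phi$ of order at most two, and it preserves evenness in $x$. Its coefficients are smooth in $s$, holomorphic in $\tau$ near $\tau^*$, and bounded uniformly in $\kappa$.

\emph{The matching problem.} Let $R=\rho e^{-\Lambda}/\varepsilon>1$, and write
\[
\phi=\sum_{n\ge0}R^{-n}f_n(s)\cos nx.
\]
We take $f$ in the space of sequences of $C^2$ functions with $f_n(-d_0)=0$ for $n\ge1$ and
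\[
\sum_{n\ge0}\big(\|f_n''\|_\infty+(1+n)\|f_n'\|_\infty+(1+n)^2\|f_n\|_\infty\big)<\infty.
\]
Then $\psi$ is constant on the bed. Let $\mc N_n$ be the coefficient of $\cos nx$ in $\mc N$. Equation \eqref{eq:phi}, together with the requirement that $\psi$ and $\psi_y$ agree with \eqref{eq:upper} at $y=-\Lambda$, becomes
\begin{subequations}\label{eq:system}
\begin{align}
f_n''-(n^2+q_\tau)f_n&=\kappa R^n\mc N_n,&&n\ge0,\label{eq:s1}\\
\big(f_0(0),f_0'(0)\big)&=(v_c-\Lambda V_0,V_0),\label{eq:s2}\\
f_n'(0)+nf_n(0)&=2(\rho\varepsilon^{-2}e^{-2\Lambda})^nV_{-n},&&n\ge1,\label{eq:s3}\\
f_n'(0)-nf_n(0)-2\rho^n\mc V(\beta)_n&=2\rho^n\big(V-\mc V(\beta)\big)_n,&&n\ge1.\label{eq:s4}
\end{align}
\end{subequations}
We write this as $\mc F(\beta,\tau,f)=\mc R(\beta,\tau,f)$, with values in $\ell^1(C[-d_0,0])\times\C^2\times\ell^1\times\ell^1$. Neither the spaces nor the holomorphic map $\mc F$ depend on $\Lambda$ or $\varepsilon$. Moreover, $\mc F$ vanishes at $(\beta^*,\tau^*,f^*)$, where
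\[
f_n^*=-\frac{\rho^nA_n}{n}\,e_n(\cdot\,;\tau^*)\quad\text{for }1\le n\le N,
\]
and $f_n^*=0$ otherwise. The Fourier norm with weights $R^{|n|}$ is submultiplicative. Together with \eqref{eq:V}, this shows that $\mc R$ is holomorphic on a fixed complex ball about this zero, and bounded there by $C(1/\Lambda+\Lambda\varepsilon)$.

The derivative of $\mc F$ at $(\beta^*,\tau^*,f^*)$ has a bounded right inverse, as we see by solving the linearization of \eqref{eq:system} with an arbitrary right-hand side. For $n=0$, \eqref{eq:s1} and \eqref{eq:s2} form an initial value problem. For $n>N$ we have $n^2+q_{\tau^*}\ge c_0n^2$. By the maximum principle, \eqref{eq:s1}, \eqref{eq:s3} and the condition at $-d_0$ determine the variation of $f_n$, with the required bounds uniformly in $n$. By Lemma~\ref{lem:polynomial}, we can then choose the variation of $\beta$ so that \eqref{eq:s4} holds for $n>N$. For $1\le n\le N$, equations \eqref{eq:s3} and \eqref{eq:s4} now prescribe initial data at $s=0$ for \eqref{eq:s1}. A variation $\dot\tau$ of $\tau$ adds $-(\rho^nA_n/n)\,\partial_\tau e_n(-d_0;\tau^*)\dot\tau$ to the value at $-d_0$. Since $A_n\ne0$, Lemma~\ref{lem:current}(ii) lets us choose $\dot\tau$ so that all these $N$ values vanish.

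By Cauchy's estimate, $\mc R$ has a small Lipschitz constant on a smaller ball when $\Lambda$ is large. The contraction principle therefore gives a real solution of \eqref{eq:system} close to $(\beta^*,\tau^*,f^*)$, for a fixed large $\Lambda$ and all sufficiently small $\varepsilon$. The two layers join smoothly, because $\Delta\psi=1$ on both sides of $y=-\Lambda$.

Finally, $\beta_1>1/4$, and the surface is $y=-b_0^2/2$ with $b_0=2\varepsilon\beta_1\cos x+O(\varepsilon^2)$ in $C^2$. Its crests are precisely the zeros of $b_0$, of which there are two in each period. They lie on $\{y=0\}$, and are thus stagnation points.
\end{proof}

\begin{remark}
The zeros of $b_0$ are simple, so these crests are of the type in Theorem~\ref{thm:local}(ii) with $k=2$, and the surface current reverses at each of them. The waves have one vorticity distribution above a streamline in the lower layer, and another one below it. We have not determined whether a rounded crest can occur over a flat bed when a single distribution describes the whole flow. By Theorem~\ref{thm:stokes}, a periodic example would need both an interior stagnation point and $\operatorname{ess\,sup}\gamma'\ge\pi^2/d^2$.
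\end{remark}

\end{document}
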